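\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\G{\mathcal G}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Failure of asymptotic completeness]{On the failure of asymptotic completeness for short-range defocusing nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d \geq 1$ and let $g$ be an increasing function with $g(0)=0$. The defocusing equation $i\partial_t u + \Delta u = g(\abs{u}^2)u$ on $\R^d$ is short-range if $\int_0^1 g(s) s^{-1-1/d} \, ds < \infty$. We ask whether all finite energy solutions of such an equation are asymptotically free in $L^2$, and we give a negative answer in every dimension. We construct a short-range defocusing equation whose non-scattering data are dense in $H^1$. It has arbitrarily small solutions that concentrate almost all of their mass on sets of velocities whose measure tends to zero. When $d \geq 3$, every $L^2$ function is nevertheless the scattering state of some solution. The nonlinearity is not a power, and the case of pure powers remains open.
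\end{abstract}

\maketitle

\section{Introduction}
Two obstructions to scattering are classical for nonlinear Schr\"odinger equations: solitary waves, which are excluded when the nonlinearity is defocusing, and a divergent nonlinear phase, which is excluded when it is short-range. In this paper we exhibit a third one. The mass of a solution can break up, at a sequence of ever finer scales, into clumps that disperse too slowly for the nonlinearity to become negligible.

\subsection{Background}
We study the Cauchy problem
\begin{equation} \label{e:NLS}
i \partial_t u + \Delta u = g(\abs{u}^2) u, \qquad u(0) = u_0 \in L^2(\R^d);
\end{equation}
a general reference is~\cite{Caz03}. The equation is called \emph{defocusing} if $g$ is non-decreasing and $g(0)=0$. A solution \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $L^2$ as $t \to \infty$, and the limit $u_+$ is then its \emph{scattering state}. \emph{Asymptotic completeness}, in its weakest form, is the statement that every solution with $u_0 \in H^1$ scatters.

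A localised free wave has density $\abs{u}^2 \approx t^{-d}$, so the nonlinearity rotates its phase by about $\int^\infty g(t^{-d}) \, dt$. The equation is called \emph{short-range} if this integral is finite, or equivalently if
\begin{equation} \label{e:Short range}
\int_0^1 \frac{g(s)}{s^{1/d}} \, \frac{ds}{s} < \infty.
\end{equation}

For the power nonlinearity $\abs{u}^p u$, condition \eqref{e:Short range} reads $p > 2/d$. Strauss~\cite{Str74} and Barab~\cite{Bar84} showed that scattering fails for $p \leq 2/d$. For energy subcritical powers $p > 4/d$, asymptotic completeness is due to Ginibre and Velo~\cite{GV85} when $d \geq 3$ and to Nakanishi~\cite{Nak99} when $d \leq 2$. These results extend to general defocusing nonlinearities of the same size; see Theorem \ref{t:Nakanishi}. The case $p = 4/d$ was settled by Dodson in a series of papers starting with~\cite{Dod12}.

In the remaining range $2/d < p < 4/d$, the known results need more than finite energy. Tsutsumi and Yajima~\cite{TY84} used the pseudoconformal law to prove scattering when $u_0 \in H^1$ and $xu_0 \in L^2$, and Burq, Georgiev, Tzvetkov and Visciglia~\cite{BGTV21} upgraded the convergence to $H^1$. Shen and Wu~\cite{SW23} lowered the weight to $\abs{x}^s$ for some $s<1$ (for all such $p$ if $d \leq 8$). Almost sure scattering for randomised data is proved in~\cite{BT24,SW23}, and sums of powers are studied in weighted spaces in~\cite{BFGV26}. In the negative direction, Lee~\cite{Lee21} showed that scattering states cannot depend on $L^2$ data with a certain H\"older regularity.

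Two recent constructions concern neighbouring problems. Chen~\cite{Che26} showed that the usual modified scattering ansatz fails for an unweighted datum of the defocusing cubic equation on the line, which is long-range. A solution that spreads without being free is constructed in~\cite{WL26} for a focusing equation. As far as we know, no example of a non-scattering solution was available for any short-range defocusing equation \eqref{e:NLS}.

\subsection{The main result}
We work in a class of nonlinearities for which the Cauchy problem is elementary.

\begin{definition}
We denote by $\G$ the set of non-decreasing functions $g \in C[0,\infty) \cap C^\infty(0,\infty)$ such that $g(0) = 0$ and
\[L(g) := \sup_{s>0} \, (g(s) + 2sg'(s)) < \infty.\]
We denote by $\G_0$ the set of those $g \in \G$ that vanish near the origin.
\end{definition}

If $g \in \G$, then $z \mapsto g(\abs{z}^2)z$ is $L(g)$-Lipschitz, and \eqref{e:NLS} has a unique global solution for every $L^2$ datum.

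\begin{theorem} \label{t:Main}
Let $d \geq 1$. There exists $g \in \G$ such that $g' > 0$ on $(0,\infty)$,
\begin{equation} \label{e:Size of g}
\lim_{s \to 0} \frac{g(s) + sg'(s)}{s^{1/d}} = 0, \qquad \int_0^1 \left( \frac{g(s) + sg'(s)}{s^{1/d}} \right)^\alpha \frac{ds}{s} < \infty \quad \text{for all } \alpha > 0,
\end{equation}
and the following claims hold.
\begin{enumerate}[(i)]
\item \label{i:Dense} The data $u_0 \in H^1$ whose solutions do not scatter are dense in $H^1$.
\item \label{i:Small} For every $\epsilon \in (0,1)$ there exist a datum with $0 < \norm{u_0}_{H^1} < \epsilon$, times $t_k \to \infty$ and sets $A_k \subset \R^d$ of measure $\abs{A_k} \to 0$ such that
\[\int_{\{x \colon x/t_k \in A_k\}} \abs{u(t_k,x)}^2 \, dx \geq (1-\epsilon) \norm{u_0}_{L^2}^2 \qquad \text{for all } k.\]
In particular, $u$ does not scatter.
\end{enumerate}
\end{theorem}

The case $\alpha = 1$ of \eqref{e:Size of g} implies \eqref{e:Short range}. Thus short-range defocusing equations need not be asymptotically complete, even for small data.

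We emphasise what is not proved. The function $g$ is a sum of steep steps placed at a lacunary sequence of densities, and the proof gives no bound $g(s) = O(s^{p/2})$ with $p > 2/d$. Theorem \ref{t:Main} therefore does not decide asymptotic completeness for the pure powers $2/d < p < 4/d$.

\subsection{Wave operators and loss of mass}
When $d \geq 3$, the other half of scattering theory does hold under \eqref{e:Short range}. The existence claim below was proved for pure powers by Nakanishi~\cite{Nak01b}, and we follow his compactness method.

\begin{proposition} \label{p:Wave operators}
Let $d \geq 3$, and suppose $g \in \G$ satisfies \eqref{e:Short range}. Then every $u_+ \in L^2$ is the scattering state of a solution of \eqref{e:NLS}. Moreover, for every solution $u$, the functions $e^{-it\Delta}u(t)$ converge weakly in $L^2$ as $t \to \infty$.
\end{proposition}

The weak limit can miss nearly all of the mass.

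\begin{corollary} \label{c:Mass loss}
Let $d \geq 3$, and let $g$ and $u$ be as in Theorem \ref{t:Main}\eqref{i:Small}. Then the weak limit $u_+$ of $e^{-it\Delta}u(t)$ satisfies $\norm{u_+}_{L^2}^2 \leq \epsilon \norm{u_0}_{L^2}^2$.
\end{corollary}

\subsection{The method}
As a wave disperses, its density passes through each step of $g$. A point of slightly higher density passes later and gains an extra phase, which diffraction then turns into a change of density. In this way a step multiplies a small ripple by a large factor $K$. The ripple costs little mass, and at earlier times it is far away from the rest of the solution. By repeating the operation we multiply the distribution of velocities by infinitely many oscillating factors. As the distribution concentrates, weaker steps yield larger values of $K$. This keeps both the total mass and the integrals in \eqref{e:Size of g} finite.

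The resulting distribution resembles a Riesz product~\cite{Rie18}, and the use of sparse steps is analogous to Pearson's construction of singular continuous spectrum~\cite{Pea78}. The conversion of amplitude into phase is familiar from ill-posedness proofs such as~\cite{CCT03}. Perturbations of constants in pseudoconformal variables were studied by Banica and Vega~\cite{BV08}.

Standard facts are collected in \textsection \ref{s:Preliminaries}. The amplification of ripples is proved in \textsection \ref{s:Periodic} and Theorem \ref{t:Main} in \textsection \ref{s:Main proof}. Proposition \ref{p:Wave operators} and Corollary \ref{c:Mass loss} are proved in \textsection \ref{s:Wave operators}.

\section{Preliminaries} \label{s:Preliminaries}
We write $\norm{\cdot}$ and $\langle \cdot,\cdot \rangle$ for the norm and inner product of $L^2(\R^d)$. The circle $\T = \R/2\pi\mathbb{Z}$ carries the normalised Lebesgue measure.

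\subsection{The Cauchy problem}
Let $g \in \G$ and $G(s) := \int_0^s g$. The solution $u \in C(\R;L^2)$ of \eqref{e:NLS} conserves the mass $\norm{u(t)}^2$. If $u$ belongs to $H^1$ at one time, then it does so at all times, and the energy
\[E_g(u(t)) := \int_{\R^d} \left( \abs{\nabla u(t)}^2 + G(\abs{u(t)}^2) \right) dx\]
is conserved; see~\cite[\textsection 3.3]{Caz03}. Since $G$ is Lipschitz, the potential energy is continuous on $L^2$. The flow is also weakly continuous.

\begin{lemma} \label{l:Weak continuity}
Suppose $g_l,g \in \G$ and $g_l \to g$ uniformly. Let $u_l$ and $u$ be solutions with nonlinearities $g_l$ and $g$. If $u_l(t_0) \rightharpoonup u(t_0)$ in $L^2$ for some $t_0$, then $u_l(t) \rightharpoonup u(t)$ for every $t \in \R$.
\end{lemma}

\begin{proof}
The functions $u_l$ and $g_l(\abs{u_l}^2)u_l$ are bounded in $L^\infty(\R;L^2)$, so $\partial_t u_l$ is bounded in $L^\infty(\R;H^{-2})$. Duhamel's formula and the local smoothing estimate $\norm{e^{it\Delta}\varphi}_{L^2(-T,T;H^{1/2}(B_R))} \leq C_{T,R} \norm{\varphi}$ of~\cite{CS88} show that $u_l$ is bounded in $L^2(-T,T;H^{1/2}(B_R))$ for all $T,R>0$. By the Aubin-Lions and Arzel\`a-Ascoli theorems, every subsequence has a further subsequence that converges in $L^2_{\mathrm{loc}}(\R^{1+d})$ and, at every time, weakly in $L^2$. The limit solves the equation with nonlinearity $g$ and equals $u(t_0)$ at $t_0$. It is therefore $u$.
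\end{proof}

The following special case of the main result of~\cite{Nak01a} is needed only for claim \eqref{i:Dense} of Theorem \ref{t:Main}. Every $g \in \G_0$ satisfies its hypotheses.

\begin{theorem} \label{t:Nakanishi}
Suppose $G(s)/s$ is non-decreasing and
\[\abs{g(\abs{z}^2)z - g(\abs{z'}^2)z'} \leq C (\abs{z}+\abs{z'})^p \abs{z-z'} \qquad \text{for all } z,z' \in \C,\]
where $p > 4/d$ and $(d-2)p < 4$. Then $e^{-it\Delta}u(t)$ converges in $H^1$ for every $u_0 \in H^1$, and $u_0 \mapsto u_+$ is a homeomorphism of $H^1$.
\end{theorem}

\subsection{The pseudoconformal transformation}
As in~\cite{TY84}, for $t > 0$ we write
\[u(t,x) = t^{-d/2} e^{i\abs{x}^2/(4t)} \, \overline{v(1/t,x/t)}.\]
The map $u(t) \mapsto v(1/t)$ is an antilinear isometry of $L^2$, and \eqref{e:NLS} becomes
\begin{equation} \label{e:Transformed}
i \partial_\tau v + \Delta v = \tau^{-2} g(\tau^d \abs{v}^2) v, \qquad \tau > 0.
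\end{equation}
The free wave $e^{it\Delta}u_+$ corresponds to the free wave $e^{i\tau\Delta}f$, where $\overline{f(2\xi)}$ is a constant multiple of $\widehat{u_+}(\xi)$. Hence $u$ scatters if and only if $v(\tau)$ converges in $L^2$ as $\tau \to 0$.

Let $g \in \G_0$ and $f \in C_c^\infty(\R^d)$. Since $e^{i\tau\Delta}f$ is bounded, it solves \eqref{e:Transformed} for small $\tau$. We denote its continuation as a solution of \eqref{e:Transformed} by $v[g,f]$ and the corresponding solution of \eqref{e:NLS} by $u[g,f]$. We call $f$ the \emph{profile} of these solutions. Letting $t \to \infty$ in the conservation laws we get
\begin{equation} \label{e:Mass and energy}
\norm{u[g,f](t)} = \norm{f}, \qquad E_g(u[g,f](t)) = \tfrac{1}{4} \norm{xf}^2.
\end{equation}
By Theorem \ref{t:Nakanishi}, the map $f \mapsto u[g,f](0)$ extends to a homeomorphism from $L^2((1+\abs{x}^2) \, dx)$ onto $H^1$.

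\subsection{The size of a step}
For $h \in \G_0 \setminus \{0\}$, let $[0,s(h)]$ be the zero set of $h$ and put
\[[h] := L(h) \, s(h)^{-1/d}.\]
The function $\omega_h(s) := s^{-1/d}(h(s) + 2sh'(s))$ vanishes for $s \leq s(h)$ and is at most $[h] \, (s(h)/s)^{1/d}$ elsewhere. Thus
\begin{equation} \label{e:Size of a step}
\sup_{s>0} \omega_h(s) \leq [h], \qquad \int_0^\infty \omega_h(s)^\alpha \, \frac{ds}{s} \leq \frac{d}{\alpha} \, [h]^\alpha \quad \text{for all } \alpha > 0.
\end{equation}
For $N \geq 1$ we denote $h^N(s) := N^{-2} h(N^{2d}s)$. Then, for all $\lambda > 0$,
\begin{equation} \label{e:Scaling}
L(h^N) = N^{-2} L(h), \qquad [h^N] = [h], \qquad [h(\lambda^{-d} \, \cdot)] = \lambda^{-1} [h].
\end{equation}

\section{The case of periodic solutions} \label{s:Periodic}
A function $v(\tau,x) = U(N^2\tau,Nx_1)$ solves \eqref{e:Transformed} with nonlinearity $h^N$ if and only if
\begin{equation} \label{e:Cell}
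i \partial_\sigma U + \partial_y^2 U = \sigma^{-2} h(\sigma^d \abs{U}^2) U, \qquad \sigma > 0.
\end{equation}
We consider \eqref{e:Cell} for $y \in \T$ and $h \in \G_0$. The right-hand side is smooth and, locally uniformly in $\sigma$, globally Lipschitz in $U$. Hence \eqref{e:Cell} is well-posed on $(0,\infty)$ in every $H^k(\T)$, $k \geq 1$, with smooth dependence on the datum, and it conserves the $L^2(\T)$ norm. A smooth solution that stays bounded as $\sigma \to 0$ is free for small $\sigma$, and so it extends smoothly to $\sigma = 0$. The solution with a constant value $z \in \C$ at time $S$ is
\begin{equation} \label{e:Constant solution}
U_z(\sigma) = z \exp \left( i \int_\sigma^S r^{-2} h(r^d \abs{z}^2) \, dr \right).
\end{equation}
The next lemma says that a steep step amplifies ripples on these solutions.

\begin{lemma} \label{l:Amplification}
There exists $C_d$ such that for every $K \geq C_d$ there is $h \in \G_0$, constant on $[1,\infty)$ and satisfying $[h] \leq C_d K^2$, with the following property. Suppose $\frac{1}{2} \leq \abs{z}^{2/d} \leq 2$, $0 \leq \theta \leq e^{-25K}$ and $S \geq 3$. Let $U$ solve \eqref{e:Cell} with
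\[U(S,y) = z (1 + \theta e^{-iS} \cos y).\]
Then $\frac{1}{2} \abs{z}^2 \leq \abs{U}^2 \leq 2 \abs{z}^2$ on $(0,S] \times \T$, and $\rho := \abs{U(0,\cdot)}^2/\abs{z}^2$ satisfies
\begin{equation} \label{e:Mean and variance}
\int_\T \rho \, dy = 1 + \frac{\theta^2}{2}, \qquad \int_\T (\rho-1)^2 \, dy \geq \left( \frac{K\theta}{10d} \right)^2.
\end{equation}
\end{lemma}

\begin{proof}
Below, $C$ depends only on $d$, and $K$ is large. Fix a non-decreasing $H \in C^\infty(\R)$ with $H = 0$ on $(-\infty,0]$ and $H = 1$ on $[1,\infty)$. We set
\[h(s) := K H \left( \frac{s^{1/d} - 1/2}{\delta} \right), \qquad \delta := \frac{1}{1000K}.\]
Then $s(h) \geq 2^{-d}$ and $L(h) \leq CK^2$, so that $[h] \leq CK^2$.

Denote $m := \abs{z}^{2/d}$ and write $U = U_z (1+\zeta)$. Then $i\partial_\sigma \zeta + \partial_y^2 \zeta = \Phi_\sigma(\zeta)$, where
\[\Phi_\sigma(\zeta) := \frac{K}{\sigma^2} \left[ H \left( \frac{\sigma m \abs{1+\zeta}^{2/d} - 1/2}{\delta} \right) - H \left( \frac{\sigma m - 1/2}{\delta} \right) \right] (1+\zeta).\]
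On the disc $\abs{\zeta} \leq \frac{1}{4}$ we have $\frac{1}{2} \leq \abs{1+\zeta}^2 \leq 2$. There $\Phi_\sigma$ vanishes identically unless $\sigma \in [\frac{1}{8},3]$, and its second derivatives are bounded by $CK^3$. We split $\Phi_\sigma(\zeta) = q(\sigma) \re \zeta + R_\sigma(\zeta)$, where
\[q(\sigma) := \frac{2K}{d \sigma} \, \partial_\sigma \left[ H \left( \frac{\sigma m - 1/2}{\delta} \right) \right] \geq 0.\]
If $\norm{\zeta}_{L^\infty} \leq \frac{1}{4}$, then $\norm{R_\sigma(\zeta)}_{H^1(\T)} \leq CK^3 \norm{\zeta}_{H^1(\T)}^2 1_{[1/8,3]}(\sigma)$. The function $q$ is supported in an interval $J \subset [\frac{1}{4},1+2\delta]$ of length at most $2\delta$, and
\begin{equation} \label{e:Integral of q}
\frac{K}{d} \leq \int_J q(\sigma) \, d\sigma \leq 8K.
\end{equation}

Let $\zeta_1$ solve the linear equation $i\partial_\sigma \zeta_1 + \partial_y^2 \zeta_1 = q \re \zeta_1$ with $\zeta_1(S) = \zeta(S)$. By \eqref{e:Integral of q}, the propagator of this equation has norm at most $e^{8K}$ on $H^1(\T)$. In particular, $\norm{\zeta_1}_{H^1} \leq e^{8K}\theta$. As long as $\norm{\zeta}_{H^1} \leq 2e^{8K}\theta$, we have $\abs{\zeta} \leq \frac{1}{4}$, and Duhamel's formula gives
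\[\norm{\zeta-\zeta_1}_{H^1} \leq CK^3 e^{24K} \theta^2 \leq \theta.\]
By continuity, these bounds hold on all of $(0,S]$. This proves the pointwise bounds on $U$. We also get $\norm{\zeta}_{L^\infty}^2 \leq Ce^{16K}\theta^2 \leq \theta$.

It remains to compute $\zeta_1$. We have $\zeta_1 = \theta (a + ia') \cos y$, where $a'' + (1+q)a = 0$ and $a(\sigma) = \cos \sigma$ to the right of $J$. Equivalently,
\begin{equation} \label{e:Volterra}
a(\sigma) = \cos \sigma - \int_\sigma^\infty \sin(r-\sigma) \, q(r) a(r) \, dr.
\end{equation}
For $\sigma \in J$ this gives $\abs{a(\sigma) - \cos \sigma} \leq 16K\delta \sup_J \abs{a} = 0.016 \sup_J \abs{a}$. Since $\cos \sigma \geq 0.53$ on $J$, it follows that $a \geq \frac{1}{2}$ on $J$. As $\sin r \geq \frac{1}{5}$ on $J$, \eqref{e:Integral of q} and \eqref{e:Volterra} yield $a(0) \leq 1 - K/(10d)$. Now $\rho - 1 = 2 \re \zeta(0) + \abs{\zeta(0)}^2$, and so
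\[\norm{\rho-1}_{L^2(\T)} \geq \sqrt{2} \left( \frac{K}{10d} - 1 \right) \theta - 3\theta \geq \frac{K\theta}{10d}.\]
The first identity in \eqref{e:Mean and variance} is the conservation of the $L^2(\T)$ norm.
\end{proof}

\section{The proof of Theorem \ref{t:Main}} \label{s:Main proof}

\subsection{Inserting a periodic solution}
We first show that a solution of \eqref{e:Cell} can be inserted at a very late time while changing the past only by a weakly small amount.

\begin{lemma} \label{l:Insertion}
Let $g,h \in \G_0$ and $f,b \in C_c^\infty(\R^d)$. For $S \geq 3$ and $x \in \R^d$, let $U_S(\cdot,x,\cdot)$ solve \eqref{e:Cell} with
\[U_S(S,x,y) = f(x) + b(x) e^{-iS} \cos y.\]
Suppose $\abs{U_S} \leq B$ on $(0,S] \times \R^d \times \T$, with $B$ independent of $S$. Then the functions $f_{S,N}(x) := U_S(0,x,Nx_1)$ belong to $C_c^\infty(\R^d)$, and there exist $\tau_0,C > 0$ such that for all large $S$,
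\begin{equation} \label{e:Insertion}
\limsup_{N \to \infty} \big\| v[g+h^N,f_{S,N}](\tau_0) - v[g,f](\tau_0) - e^{i\tau_0\Delta}(b \cos Nx_1) \big\| \leq \frac{C}{S}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $s_0 > 0$ such that $g = h = 0$ on $[0,s_0]$, and $\sigma_0 \in (0,1)$ such that $\sigma_0^d (B+1)^2 \leq s_0$. Then $U_S$ is free for $\sigma \leq \sigma_0$. It is smooth on $[0,S] \times \R^d \times \T$ and compactly supported in $x$, which proves the first claim.

If $F \in C_c^\infty(\R^d \times \T)$, then
\begin{equation} \label{e:Two-scale}
e^{i\sigma N^{-2}\Delta} [F(x,Nx_1)] - (e^{i\sigma\partial_y^2}F)(x,Nx_1) \to 0 \quad \text{in } L^2 \cap L^\infty \text{ as } N \to \infty,
\end{equation}
uniformly for bounded $\sigma$. This follows by expanding $F$ in a Fourier series in $y$ and applying dominated convergence to the Galilean identity
\[e^{i\tau\Delta}(c \, e^{inNx_1}) = e^{inNx_1 - in^2N^2\tau} (e^{i\tau\Delta}c)(x - 2nN\tau e_1).\]

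Denote $v := v[g+h^N,f_{S,N}]$. We compare $v$ with
\[V(\tau,x) := \begin{cases} U_S(N^2\tau,x,Nx_1), & \tau \leq S/N^2, \\ e^{i\tau\Delta}(f + b\cos Nx_1), & \tau > S/N^2. \end{cases}\]
Both $V$ and $e^{i\tau\Delta}f$ are bounded by a constant $B'$ that is independent of $S$ and $N$. We fix $\tau_0$ such that $4\tau_0^d (B')^2 \leq s_0$. Then $v[g,f](\tau_0) = e^{i\tau_0\Delta}f$, and so we need to estimate $w := v - V$ at $\tau_0$. In the rest of the proof, constants $C$ are independent of $S$ and $N$, and $o(1)$ refers to the limit $N \to \infty$ with $S$ fixed.

Let $\tau_1 := \sigma_0/N^2$. By \eqref{e:Two-scale}, for large $N$ we have $\abs{e^{i\tau\Delta}f_{S,N}} \leq B+1$ on $(0,\tau_1]$. Neither $g$ nor $h^N$ acts on this wave, so $v = e^{i\tau\Delta}f_{S,N}$ on $(0,\tau_1]$. Again by \eqref{e:Two-scale}, $\norm{w(\tau_1)} = o(1)$, and the jump of $V$ at $S/N^2$ has norm $o(1)$.

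Away from the jump, consider the residual
\[\mathcal{R} := i\partial_\tau V + \Delta V - \tau^{-2} h^N(\tau^d \abs{V}^2) V.\]
For $\tau < S/N^2$ it equals $(2N\partial_{x_1}\partial_y U_S + \Delta_x U_S)(N^2\tau,x,Nx_1)$. For $\tau > S/N^2$ we have $\norm{\mathcal{R}(\tau)} \leq C N^{-2}\tau^{-2}$. Therefore $\int_{\tau_1}^{\tau_0} \norm{\mathcal{R}(\tau)} \, d\tau \leq C/S + o(1)$.

Next we bound the nonlinear terms in the equation for $w$. The difference of the terms that contain $h^N$ is at most $L(h) N^{-2}\tau^{-2} \abs{w}$. If $\tau \leq \tau_0$ and $g(\tau^d\abs{v}^2) \neq 0$, then $\abs{v} > 2B'$ and hence $\abs{v} \leq 2\abs{w}$. Since $g(s) \leq Cs^{2/d}$, we obtain
\[\tau^{-2} g(\tau^d \abs{v}^2) \abs{v} \leq C \abs{w}^{1+4/d} \qquad \text{for } \tau \leq \tau_0.\]
Let $Y(\tau)$ be the norm of $w$ in $L^{2+4/d}([\tau_1,\tau] \times \R^d)$, and let $X(\tau) := Y(\tau) + \sup_{[\tau_1,\tau]} \norm{w}$. The Strichartz estimates~\cite[Theorem 2.3.3]{Caz03} show that $X$ is finite and that
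\[X(\tau) \leq \frac{C}{S} + o(1) + C Y(\tau)^{1+4/d} + C \int_{\tau_1}^\tau \frac{X(r)}{N^2 r^2} \, dr, \qquad \tau_1 \leq \tau \leq \tau_0.\]
As $\int_{\tau_1}^\infty N^{-2}r^{-2} \, dr = 1/\sigma_0$, Gronwall's inequality removes the last term at the expense of enlarging $C$. The function $Y \leq X$ is continuous and vanishes at $\tau_1$. For large $S$ and $N$, a continuity argument now gives $X(\tau_0) \leq C/S + o(1)$.
\end{proof}

\subsection{One step of the construction}
We measure the progress of the construction by the function
\[\Theta(s) := \begin{cases} 2s, & 0 \leq s \leq e, \\ s \, (1 + (\log s)^{-1/4}), & s \geq e. \end{cases}\]
It satisfies $s \leq \Theta(s) \leq 2s$, and for large $s$,
\begin{equation} \label{e:Concavity}
0 \leq \Theta'(s) \leq 2, \qquad s\Theta''(s) \leq -\tfrac{1}{8} (\log s)^{-5/4}.
\end{equation}
Thus $\int \Theta(\abs{f}^2)$ controls the mass, and it decreases when the mass concentrates. We denote $\theta_j := \exp(-25j^{3/4})$.

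\begin{proposition} \label{p:Step}
There exists $j_* = j_*(d)$ with the following property. Let $g \in \G_0$, $f^1,\dots,f^k \in C_c^\infty(\R^d)$ and $j \geq j_*$. Suppose $D$ is an open set such that
\[2^{j-1} < \abs{f^1}^{2/d} < 2^{j+1} \quad \text{on } D, \qquad \int_D \abs{f^1}^2 \geq j^{-2}.\]
Then there exist sequences $h_l \in \G_0$ and $f^n_l \in C_c^\infty(\R^d)$, $l \geq 1$, such that
\begin{enumerate}[(a)]
\item \label{i:Cost} $[h_l] \leq C_d \, j^{3/2} 2^{-j}$, $L(h_l) \to 0$, and $h_l$ is constant on $[1/l,\infty)$;
\item \label{i:Weak} $u[g+h_l,f^n_l](t) \rightharpoonup u[g,f^n](t)$ as $l \to \infty$, for all $n \leq k$ and $t \in \R$;
\item \label{i:Modulus} $\abs{f^1_l} = \abs{f^1}$ outside $D$, and $\abs{f^n_l} = \abs{f^n}$ everywhere if $n \geq 2$;
\item \label{i:Gain} $\norm{f^1_l} \geq \norm{f^1}$ and $\int_D \Theta(\abs{f^1_l}^2) \leq \int_D \Theta(\abs{f^1}^2) - \frac{1}{3} j^{-2} \theta_j^2$.
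\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde{h}$ be given by Lemma \ref{l:Amplification} with $K = j^{3/4}$, and put $h := \tilde{h}(2^{-jd} \, \cdot)$. Multiplication by $2^{jd/2}$ maps solutions of \eqref{e:Cell} for $\tilde{h}$ to solutions for $h$. Hence the conclusions of the lemma on $U$ hold for $h$ when $2^{j-1} \leq \abs{z}^{2/d} \leq 2^{j+1}$ and $0 \leq \theta \leq \theta_j$.

Choose $\chi \in C_c^\infty(D)$ with $0 \leq \chi \leq 1$ and $\int \chi^2 \abs{f^1}^2 \geq \frac{1}{2} j^{-2}$. We apply Lemma \ref{l:Insertion} to $f^1$ with $b = \theta_j \chi f^1$ and to the other profiles with $b = 0$. Its boundedness hypothesis follows from Lemma \ref{l:Amplification} where $b \neq 0$ and from \eqref{e:Constant solution} elsewhere. By \eqref{e:Constant solution}, the resulting profiles $f^n_{S,N}$ satisfy \eqref{i:Modulus}.

We next check \eqref{i:Gain} for fixed $S$ and large $N$. Let $x \in D$, and denote $s := \abs{f^1(x)}^2$, $\theta := \theta_j \chi(x)$ and $\rho(y) := \abs{U_S(0,x,y)}^2/s$. Since $\frac{1}{2} \leq \rho \leq 2$, Taylor's formula and \eqref{e:Concavity} give, for large $j$ and some $c = c(d) > 0$,
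\[\Theta(s\rho) \leq \Theta(s) + \Theta'(s) \, s (\rho-1) - c \, j^{-5/4} s (\rho-1)^2.\]
We integrate over $\T$ and use \eqref{e:Mean and variance} with $K^2 = j^{3/2}$. If $j_*$ is large enough, we get
\[\int_\T \Theta(s\rho) \, dy \leq \Theta(s) + s\theta^2 - \frac{c \, j^{1/4}}{100d^2} \, s\theta^2 \leq \Theta(s) - s\theta^2.\]
By periodic averaging, it follows that
\begin{align*}
\lim_{N \to \infty} \int_D \Theta(\abs{f^1_{S,N}}^2) &\leq \int_D \Theta(\abs{f^1}^2) - \theta_j^2 \int \chi^2 \abs{f^1}^2, \\
\lim_{N \to \infty} \norm{f^1_{S,N}}^2 &= \norm{f^1}^2 + \frac{\theta_j^2}{2} \int \chi^2 \abs{f^1}^2.
\end{align*}
Thus \eqref{i:Gain} holds for large $N$.

Finally, take $S_l \to \infty$ and let $N_l \to \infty$ fast enough. Set $h_l := h^{N_l}$ and $f^n_l := f^n_{S_l,N_l}$. Claim \eqref{i:Cost} follows from \eqref{e:Scaling}. Since $b \cos N_l x_1 \rightharpoonup 0$, estimate \eqref{e:Insertion} gives \eqref{i:Weak} at $t = 1/\tau_0$, and Lemma \ref{l:Weak continuity} extends it to all $t$.
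\end{proof}

\subsection{The iteration}
We construct $g$ together with countably many non-scattering solutions. Fix a dense sequence $(\varphi_n)_{n \geq 1}$ in $H^1$ such that $\varphi_n = 0$ for all even $n$. Fix also a sequence of indices $n(k) \in \{1,\dots,k\}$ that takes every positive integer value infinitely often. In order to make $g'$ positive, choose $e_k \in \G_0$ such that $\{e_k' > 0\} = (\frac{1}{k+2},\frac{1}{k})$, and choose $g_1 \in \G_0$ with $g_1' > 0$ on $(\frac{1}{2},\infty)$.

We define functions $g_1 \leq g_2 \leq \cdots$ in $\G_0$ and profiles $f^n_k \in C_c^\infty(\R^d)$, $n \leq k$, and we write $u^n_k := u[g_k,f^n_k]$ and $v^n_k := v[g_k,f^n_k]$. At the beginning of stage $k$, the function $g_k$ and the profiles $f^n_k$ with $n < k$ are known. The stage has two parts.

\emph{Part 1: starting a new solution.} Put $n = k$. By Theorem \ref{t:Nakanishi} there exists $\tilde{f}_n \in C_c^\infty(\R^d \setminus \{0\})$ such that $\psi_n := u[g_n,\tilde{f}_n](0)$ satisfies $\norm{\psi_n - \varphi_n}_{H^1} \leq 1/n$. For even $n$ we take $\tilde{f}_n = 0$. There exists $\beta_n \in (0,\frac{1}{2})$ such that for $\varphi \in H^1$,
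\begin{equation} \label{e:Beta}
\norm{\varphi - \psi_n} \leq \beta_n, \quad E_{g_n}(\varphi) \leq E_{g_n}(\psi_n) + \beta_n \quad \Longrightarrow \quad \norm{\varphi - \psi_n}_{H^1} \leq \frac{1}{n}.
\end{equation}
Indeed, the potential energy is continuous on $L^2$, and $L^2$ convergence to $\psi_n$ together with $\limsup \norm{\nabla \varphi} \leq \norm{\nabla \psi_n}$ implies $H^1$ convergence.

Next choose $M_n \in (0,\beta_n)$ so small that
\begin{equation} \label{e:Choice of M}
\norm{u[g_n,\tilde{f}_n + f](0) - \psi_n} + \sqrt{3M_n} \leq \beta_n
\end{equation}
for all $f \in C_c^\infty(B_1)$ with $\norm{f}^2 = M_n$. This is possible by Theorem \ref{t:Nakanishi}, or simply by \eqref{e:Mass and energy} if $n$ is even. Then choose $j_n \geq \max\{j_*,n\}$ and an open ball $\Omega_n \subset B_1$, disjoint from the support of $\tilde{f}_n$, such that
\begin{equation} \label{e:Light levels}
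2^{dj_n} \abs{\Omega_n} + \sum_{j \geq j_n} j^{-2} \leq \frac{M_n}{2n}.
\end{equation}
We set $f^n_n := \tilde{f}_n + f$ for some $f \in C_c^\infty(\Omega_n)$ with $\norm{f}^2 = M_n$. The following properties hold for $k = n$, and Part 2 will preserve them:
\begin{equation} \label{e:Invariants}
\abs{f^n_k} = \abs{\tilde{f}_n} \text{ outside } \Omega_n, \qquad M_n \leq \int_{\Omega_n} \abs{f^n_k}^2 \leq \int_{\Omega_n} \Theta(\abs{f^n_k}^2) \leq 2M_n.
\end{equation}

\emph{Part 2: adding a step.} Choose $t_k \geq k$ such that
\begin{equation} \label{e:Choice of times}
\norm{v^n_k(1/t_k) - f^n_k} \leq \frac{1}{k} \qquad \text{for all } n \leq k.
\end{equation}
For $n = n(k)$, consider the open sets
\[D_j := \{x \in \Omega_n \colon 2^{j-1} < \abs{f^n_k(x)}^{2/d} < 2^{j+1}\}, \qquad j \geq j_n.\]
By \eqref{e:Light levels} and \eqref{e:Invariants}, we have $\int_{D_j} \abs{f^n_k}^2 \geq j^{-2}$ for at least one $j \geq j_n$. Let $j(k)$ be the smallest such $j$. By minimality, \eqref{e:Light levels} and \eqref{e:Invariants}, the set $A_k := \{x \in \Omega_n \colon \abs{f^n_k(x)}^{2/d} \geq 2^{j(k)}\}$ satisfies
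\begin{equation} \label{e:Concentration}
\int_{\Omega_n \setminus A_k} \abs{f^n_k}^2 \leq \frac{M_n}{2n}, \qquad \abs{A_k} \leq 2^{-dj(k)}, \qquad \text{where } n = n(k).
\end{equation}

We apply Proposition \ref{p:Step} to $g_k$ and $f^1_k,\dots,f^k_k$, with $f^{n(k)}_k$ in the role of the first profile, $j = j(k)$ and $D = D_{j(k)}$. We select a term far out in the resulting sequences and denote it by $\hat{h}_k$ and $f^n_{k+1}$, $n \leq k$. We then set
\[g_{k+1} := g_k + \hat{h}_k + \eta_k e_k\]
with $\eta_k > 0$ small. These choices are made so that $\hat{h}_k$ is constant on $[1/k,\infty)$, the numbers $L(\hat{h}_k)$, $L(\eta_k e_k)$ and $[\eta_k e_k]$ are at most $2^{-k}$, and
\begin{equation} \label{e:Almost orthogonality}
\abs{\langle u^n_{k+1}(t) - u^n_k(t), u^n_l(t) \rangle} < 2^{-k} M_n \qquad \text{for } n \leq l \leq k \text{ and } t \in \{0,t_l\}.
\end{equation}
For $\eta_k = 0$, the finitely many conditions \eqref{e:Almost orthogonality} can be met by Proposition \ref{p:Step}\eqref{i:Weak}. They persist for small $\eta_k > 0$ by Lemma \ref{l:Weak continuity}, because $u^n_{k+1}(t)$ does not depend on $\eta_k$ for large $t$. By claims \eqref{i:Modulus} and \eqref{i:Gain} of Proposition \ref{p:Step}, \eqref{e:Invariants} is preserved and $\norm{f^n_{k+1}} \geq \norm{f^n_k}$. This completes stage $k$.

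\subsection{The passage to the limit}

\begin{proof}[Proof of Theorem \ref{t:Main}]
We first study the nonlinearity. Fix $n$. The quantity $\int_{\Omega_n} \Theta(\abs{f^n_k}^2)$ lies in $[0,1]$ and is non-increasing in $k$. It drops by at least $\frac{1}{3} j^{-2}\theta_j^2$ at each stage with $n(k) = n$ and $j(k) = j$. Consequently,
\begin{equation} \label{e:Number of steps}
\#\{k \colon n(k) = n, \ j(k) = j\} \leq 3j^2 \exp(50j^{3/4}).
\end{equation}
The set in \eqref{e:Number of steps} is empty unless $n \leq j$. Hence, by Proposition \ref{p:Step}\eqref{i:Cost},
\[\sum_{k=1}^\infty [\hat{h}_k]^\alpha \leq \sum_{j=1}^\infty 3j^3 \exp(50j^{3/4}) \, (C_d \, j^{3/2} 2^{-j})^\alpha < \infty \qquad \text{for all } \alpha > 0.\]
Define
\[g := \lim_{k \to \infty} g_k = g_1 + \sum_{k=1}^\infty (\hat{h}_k + \eta_k e_k).\]
The series converges uniformly, and on every interval $[s,\infty)$, $s>0$, all but finitely many terms are constant. Thus $g$ is smooth on $(0,\infty)$, $g' > 0$ and $L(g) < \infty$. By \eqref{e:Size of a step}, the function $s^{-1/d}(g + 2sg')$ is a uniformly convergent sum of functions that vanish near $0$. This gives the first claim in \eqref{e:Size of g}. For $\alpha \leq 1$, the second one follows from \eqref{e:Size of a step} and the subadditivity of $r \mapsto r^\alpha$. For $\alpha > 1$ it then follows by boundedness.

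We next pass to the limit in the solutions. Fix $n$. The masses $m_k := \norm{f^n_k}^2$ are non-decreasing, and their limit $m$ satisfies $m \leq m_n + M_n$ by \eqref{e:Invariants}. Let $n \leq l \leq k$ and $t \in \{0,t_l\}$. By \eqref{e:Mass and energy} and \eqref{e:Almost orthogonality},
\begin{equation} \label{e:Cauchy}
\begin{aligned}
\norm{u^n_k(t) - u^n_l(t)}^2 &= m_k - m_l - 2 \re \langle u^n_k(t) - u^n_l(t), u^n_l(t) \rangle \\
&\leq m - m_l + 2^{2-l} M_n.
\end{aligned}
\end{equation}
In particular, $u^n_k(0)$ converges in $L^2$ as $k \to \infty$. Let $u^n$ be the solution of \eqref{e:NLS} with the limit as its datum, and let $v^n$ be its transform. Lemma \ref{l:Weak continuity} gives $u^n_k(t) \rightharpoonup u^n(t)$ for all $t$, so the bound \eqref{e:Cauchy} also holds with $u^n$ in place of $u^n_k$. Combining it with \eqref{e:Choice of times} we obtain
\begin{equation} \label{e:Shadowing}
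\lim_{l \to \infty} \norm{v^n(1/t_l) - f^n_l} = 0, \qquad \norm{u^n(0) - u^n_n(0)}^2 \leq 3M_n.
\end{equation}

Since $g_n \leq g_k$, formulas \eqref{e:Mass and energy} and \eqref{e:Invariants} give
\[E_{g_n}(u^n_k(0)) \leq E_{g_k}(u^n_k(0)) = \tfrac{1}{4} \norm{xf^n_k}^2 \leq \tfrac{1}{4} \norm{x\tilde{f}_n}^2 + M_n \leq E_{g_n}(\psi_n) + \beta_n.\]
By lower semicontinuity, $u^n(0)$ belongs to $H^1$ and obeys the same bound. Now \eqref{e:Beta}, \eqref{e:Choice of M} and \eqref{e:Shadowing} imply that
\begin{equation} \label{e:Close to targets}
\norm{u^n(0) - \varphi_n}_{H^1} \leq \frac{2}{n}.
\end{equation}

Finally, let $k \to \infty$ along the stages with $n(k) = n$. By \eqref{e:Number of steps} we have $j(k) \to \infty$, and so $\abs{A_k} \to 0$. By \eqref{e:Invariants}, \eqref{e:Concentration} and \eqref{e:Shadowing},
\begin{equation} \label{e:Final concentration}
\liminf_{k} \int_{A_k} \abs{v^n(1/t_k)}^2 \geq \left( 1 - \frac{1}{2n} \right) \lim_{k} \int_{\Omega_n} \abs{f^n_k}^2 \geq \frac{M_n}{2}.
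\end{equation}
Hence $v^n(\tau)$ does not converge in $L^2$ as $\tau \to 0$, and $u^n$ does not scatter. Every ball in $H^1$ contains infinitely many $\varphi_n$, so \eqref{e:Close to targets} proves claim \eqref{i:Dense}.

If $n$ is even, then $0 < \norm{u^n(0)}_{H^1} \leq 2/n$ and the profiles $f^n_k$ vanish outside $\Omega_n$. The limit in the middle of \eqref{e:Final concentration} then equals $\norm{u^n(0)}^2$. Taking $n > 2/\epsilon$ and discarding finitely many $k$ we obtain claim \eqref{i:Small}.
\end{proof}

\section{The proofs of Proposition \ref{p:Wave operators} and Corollary \ref{c:Mass loss}} \label{s:Wave operators}

\begin{proof}[Proof of Proposition \ref{p:Wave operators}]
Let $v$ solve \eqref{e:Transformed} with $\norm{v(\tau)} \leq M$, and let $\varphi$ be a Schwartz function. We split $\R^d$ into the set $\{\abs{v} \leq 1\}$ and the sets $\{2^{j-1} < \abs{v}^{2/d} \leq 2^j\}$, $j \geq 1$. On the $j$th set, $\abs{v} \leq 2^{-(j-1)d/2} \abs{v}^2$. Since $e^{i\tau\Delta}\varphi$ is bounded in $L^2 \cap L^\infty$ and $g$ is non-decreasing, we get
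\begin{equation} \label{e:Weak Cauchy}
\abs{\partial_\tau \langle v(\tau), e^{i\tau\Delta}\varphi \rangle} \leq C_{M,\varphi} \sum_{j=0}^\infty 2^{-jd/2} \tau^{-2} g((2^j\tau)^d).
\end{equation}
The integral of the sum over $(0,\infty)$ equals $\sum_j 2^{j(1-d/2)} \int_0^\infty r^{-2} g(r^d) \, dr$. It is finite because $d \geq 3$, $g$ is bounded and \eqref{e:Short range} holds. Thus $e^{-i\tau\Delta}v(\tau)$ converges weakly as $\tau \to 0$. Equivalently, $e^{-it\Delta}u(t)$ converges weakly as $t \to \infty$.

Given $f \in L^2$, let $v_l$ solve \eqref{e:Transformed} with $v_l(1/l) = e^{i\Delta/l}f$. By Lemma \ref{l:Weak continuity}, a subsequence converges weakly at every $\tau > 0$ to a solution $v$ with $\norm{v(\tau)} \leq \norm{f}$. As \eqref{e:Weak Cauchy} is uniform in $l$, we have $v(\tau) \rightharpoonup f$ as $\tau \to 0$. The bound on the norm makes the convergence strong. Hence the corresponding solution $u$ scatters to the state determined by $f$, which is an arbitrary element of $L^2$.
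\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Mass loss}]
Let $f$ be the weak limit of $v(\tau)$ as $\tau \to 0$, so that $\norm{f} = \norm{u_+}$. Since $\abs{A_k} \to 0$, the functions $v(1/t_k) 1_{\R^d \setminus A_k}$ also converge weakly to $f$. Their squared norms are at most $\epsilon \norm{u_0}^2$, and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV08} V. Banica and L. Vega, \emph{On the Dirac delta as initial condition for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{25} (2008), 697--711.

\bibitem{Bar84} J. E. Barab, \emph{Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{25} (1984), 3270--3273.

\bibitem{BFGV26} J. Bellazzini, L. Forcella, V. Georgiev and N. Visciglia, \emph{Pseudoconformal characterizations of scattering in weighted Sobolev spaces for non-scaling-invariant mass-subcritical NLS}, arXiv:2611.14390.

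\bibitem{BGTV21} N. Burq, V. Georgiev, N. Tzvetkov and N. Visciglia, \emph{$H^1$ scattering for mass-subcritical NLS with short-range nonlinearity and initial data in $\Sigma$}, arXiv:2111.07802.

\bibitem{BT24} N. Burq and L. Thomann, \emph{Almost sure scattering for the one dimensional nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc. \textbf{296} (2024).

\bibitem{Caz03} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics, vol. 10, Amer. Math. Soc., 2003.

\bibitem{Che26} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

\bibitem{CCT03} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CS88} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. \textbf{1} (1988), 413--439.

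\bibitem{Dod12} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d \geq 3$}, J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{GV85} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. \textbf{64} (1985), 363--401.

\bibitem{Lee21} G. E. Lee, \emph{Breakdown of regularity of scattering for mass-subcritical NLS}, Int. Math. Res. Not. IMRN (2021), 3571--3596.

\bibitem{Nak99} K. Nakanishi, \emph{Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. \textbf{169} (1999), 201--225.

\bibitem{Nak01a} K. Nakanishi, \emph{Remarks on the energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations}, Tohoku Math. J. \textbf{53} (2001), 285--303.

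\bibitem{Nak01b} K. Nakanishi, \emph{Asymptotically-free solutions for the short-range nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. \textbf{32} (2001), 1265--1271.

\bibitem{Pea78} D. B. Pearson, \emph{Singular continuous measures in scattering theory}, Comm. Math. Phys. \textbf{60} (1978), 13--36.

\bibitem{Rie18} F. Riesz, \emph{\"Uber die Fourierkoeffizienten einer stetigen Funktion von beschr\"ankter Schwankung}, Math. Z. \textbf{2} (1918), 312--315.

\bibitem{SW23} J. Shen and Y. Wu, \emph{Scattering for defocusing mass sub-critical NLS}, arXiv:2310.14688.

\bibitem{Str74} W. A. Strauss, \emph{Nonlinear scattering theory}, Scattering Theory in Mathematical Physics, Reidel, Dordrecht, 1974, pp. 53--78.

\bibitem{TY84} Y. Tsutsumi and K. Yajima, \emph{The asymptotic behavior of nonlinear Schr\"odinger equations}, Bull. Amer. Math. Soc. (N.S.) \textbf{11} (1984), 186--188.

\bibitem{WL26} \emph{Existence of nontrivial weakly localized asymptotic states for focusing NLS}, preprint, arXiv:2612.38164.

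\end{thebibliography}

\end{document}
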